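\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Optimal Gaussian approximation for log-concave marginals
of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a random $k$-dimensional marginal of an isotropic, log-concave
measure in $\RR^n$ has expected relative entropy at most $Ck^3/n^2$ with respect
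to the standard Gaussian. The order is best possible for every $1\leq k\leq n$.
For $k=1$, this upgrades Klartag's bound $C/n$ from the Kolmogorov distance to
total variation. For growing $k$, it shows that typical marginals are
asymptotically Gaussian when $k=o(n^{2/3})$, and in general no further. For
symmetric measures the corresponding sharp range is $k=o(n^{3/4})$.
\end{abstract}

\section{Introduction}

We determine the rate of convergence, and the range of dimensions, in the central
limit theorem for convex sets \cite{Kclt, Kpower}. A random vector $X$ in $\RR^n$
is \emph{log-concave} if it has a density whose logarithm is concave, and it is
\emph{isotropic} if $\EE X=0$ and $\Cov(X)=\Id$. On any Euclidean space, let
$\gamma$ be the standard Gaussian measure and let $\varphi$ be its density. The
relative entropy of a random vector $Y$ with density $p$ is
$$ D(Y)=\int p\log\frac{p}{\varphi}. $$
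Let $\sigma_{n,k}$ be the uniform probability measure on the Grassmannian
$G_{n,k}$ of $k$-dimensional subspaces of $\RR^n$. For $E\in G_{n,k}$ let
$X_E=\Proj_E X$ be the orthogonal projection, and put
$$ d_E=\sup_{B\subseteq E}|\PP(X_E\in B)-\gamma(B)|,
\qquad \cD_k(X)=\int_{G_{n,k}}D(X_E)\,d\sigma_{n,k}(E). $$
The supremum is over Borel sets, so $d_E$ is the total variation distance.

\begin{theorem}\label{thm_main}
For every isotropic, log-concave random vector $X$ in $\RR^n$ and every
$1\leq k\leq n$,
$$ \cD_k(X)\leq C\,\frac{k^3}{n^2}. $$
If all third moments of $X$ vanish, for instance if $X$ and $-X$ have the same
law, then
$$ \cD_k(X)\leq C\left(\frac{k^2}{n^2}+\frac{k^4}{n^3}\right). $$
The constant $C$ is universal.
\end{theorem}

Pinsker's inequality gives $2d_E^2\leq D(X_E)$, and Talagrand's inequality for the
quadratic Wasserstein distance gives $W_2(X_E,\gamma)^2\leq 2D(X_E)$. Hence:

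\begin{corollary}\label{cor_main}
For every isotropic, log-concave $X$ in $\RR^n$ and every $1\leq k\leq n$,
$$ \sqrt{\int_{G_{n,k}}\left[d_E^2+W_2(X_E,\gamma)^2\right]d\sigma_{n,k}(E)}
\leq C\,\frac{k^{3/2}}{n}. $$
\end{corollary}

Two product measures show that these estimates cannot be improved for any $k$.
They also show that Gaussian approximation fails completely beyond the
dimensions $n^{2/3}$ and $n^{3/4}$.

\begin{proposition}\label{prop_sharp}
Either let $X$ have independent, centered exponential coordinates of variance one
and put $\eps^2=k^3/n^2$, or let $X$ be uniform in $[-\sqrt3,\sqrt3]^n$ and put
$\eps^2=k^2/n^2+k^4/n^3$. In both cases, for all $1\leq k\leq n$,
$$ \cD_k(X)\geq c\eps^2,\qquad
\int d_E^2\,d\sigma_{n,k}\geq c\min\{1,\eps^2\},\qquad
\int d_E\,d\sigma_{n,k}\geq 1-\frac{C}{\eps^2}. $$
\end{proposition}

For $k=1$, Klartag \cite[Theorem 1.1]{K26} proved that the Kolmogorov distance to
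the Gaussian has quadratic mean at most $C/n$. This removed the logarithm from a
bound of Bobkov, Chistyakov and G\"otze \cite{BCG}. Hu \cite{Hu} obtained the rate
$1/n$ for the distance $W_1$, and showed that exponential coordinates attain it.
For independent coordinates this rate goes back to Klartag and Sodin \cite{KS}.
Since $d_E$ dominates the Kolmogorov distance and $W_2\geq W_1$, the case $k=1$
of Corollary \ref{cor_main} strengthens the bounds of both \cite{K26} and
\cite{Hu}.

\medskip
For $k>1$, Klartag \cite{Kpower} proved approximation in total variation for
$k\leq cn^{\alpha}$, with error $Cn^{-\alpha}$, where $\alpha>0$ is a small
universal exponent. Eldan and Klartag \cite{EK} gave a pointwise version. Without
log-concavity, Meckes \cite{Meckes} found the threshold $2\log n/\log\log n$ for
the bounded-Lipschitz distance. Reeves \cite{Reeves} treated projections by
Gaussian matrices, in $W_2$ and, after adding noise, in relative entropy. A recent
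discussion is in Arnese and Lacker \cite{AL}. We know of no earlier result
identifying the correct exponent for log-concave measures. At the endpoint $k=n$,
Theorem \ref{thm_main} is the entropic form of the slicing theorem
\cite{KLslicing}, which is one of our inputs.

\medskip
The two cases of Theorem \ref{thm_main} come from a single estimate in terms of
cumulants. Let $\Lambda(z)=\log\EE e^{\langle z,X\rangle}$, which is analytic near
the origin, and let $\kappa_j=\kappa_j(X)=\nabla^j\Lambda(0)$. We write $|S|$ for
the Hilbert-Schmidt norm of a tensor $S$.

\begin{theorem}\label{thm_main2}
Let $X$ be isotropic and log-concave in $\RR^n$, let $1\leq k\leq n$, and put
$\lambda=k/n$. For every integer $q\geq3$,
\begin{equation}\label{eq_main2}
c_q\sum_{3\leq j<q}\lambda^j|\kappa_j|^2\ \leq\ \cD_k(X)\ \leq\
C_q\Big(\sum_{3\leq j<q}\lambda^j|\kappa_j|^2+n\lambda^q+\lambda^2\Big).
\end{equation}
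\end{theorem}

The proof starts with the noisy vector
$$ X^\sharp=(X+Z)/\sqrt2, $$
where $Z$ is an independent standard Gaussian. In Section \ref{sec_noisy} we bound
$\cD_k(X^\sharp)$ using a higher-order Stein kernel, most of which is annihilated
by a random projection. The construction of such kernels from a Poincar\'e
inequality is due to Courtade, Fathi and Pananjady \cite{CFP} and Fathi
\cite{Fathi}. Their use for bounding Fisher information after smoothing is from
Ledoux, Nourdin and Peccati \cite{LNP} and \cite{Fathi}.

The main difficulty is to remove the noise without losing in the rate. We show in
Section \ref{sec_remove} that one noiseless coordinate can be traded for a bounded
number of noisy ones, at a cost of $C/n^2$. Revealing random coordinates one at a
time, and applying a central limit theorem to the conditional law, is an idea of
Reeves and Pfister \cite{RP}. The sharp one-dimensional theorem that we need for
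these conditional laws is proved in Section \ref{sec_one}. As in \cite{Reeves} it
rests on a second moment of the density, and as in \cite{Hu, K26} on the Taylor
expansion of a two-point kernel.

\medskip
Besides classical facts about Gaussians and the stability of log-concavity under
products, linear images and conditioning, we use three results on a log-concave
vector $Y$ in $\RR^m$.
\begin{itemize}
\item The Kannan-Lov\'asz-Simonovits inequality, proved by Bizeul, Klartag and
Lehec \cite[Theorem 1.1]{BKL} using a criterion of Song and Zhang (see also
\cite{BK}). For locally Lipschitz $f$ with $\EE f(Y)^2<\infty$,
\begin{equation}\label{eq_KLS}
\Var f(Y)\leq C\|\Cov(Y)\|_{op}\,\EE|\nabla f(Y)|^2.
\end{equation}
This is a stronger input than the moment bounds used in \cite{Hu, K26}.
\item The slicing theorem of Klartag and Lehec \cite{KLslicing}, in its standard
functional form. If $Y$ is isotropic with density $p$, then
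\begin{equation}\label{eq_slicing}
\sup p\leq C^m,\qquad\text{and hence}\qquad D(Y)\leq Cm.
\end{equation}
\item The reverse H\"older inequality \cite[Theorem 7]{CW}. For a polynomial $Q$
of degree $d$ and $r\geq1$,
\begin{equation}\label{eq_CW}
(\EE|Q(Y)|^r)^{1/r}\leq C_{d,r}\,\EE|Q(Y)|.
\end{equation}
\end{itemize}
The letters $c,C$ stand for positive constants that may differ between occurrences
and depend only on their subscripts, if any. We write $\EE_E$ for integration
against $\sigma_{n,k}$, and $\EE_\theta$ for the average over the unit sphere.

\section{Grassmannian averages of cumulants and noisy marginals}\label{sec_noisy}

In this section $X$ is isotropic and log-concave in $\RR^n$, and $\lambda=k/n$.
For a symmetric tensor $S$ of order $j$, put $S_E=\Proj_E^{\otimes j}S$. Let
$\tr S$ be the contraction of two indices, so that $|\tr S|^2\leq n|S|^2$. Note
that $\kappa_j(X_E)=(\kappa_j)_E$.

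\begin{lemma}\label{lem_tensor}
With $\Sigma=\sum_{0\leq r\leq j/2}\lambda^{j-r}n^{-r}|\tr^rS|^2$, we have
$$ c_j\Sigma\leq\EE_E|S_E|^2\leq\left(\EE_E|S_E|^4\right)^{1/2}\leq C_j\Sigma. $$
In particular,
$c_j\lambda^j|S|^2\leq\EE_E|S_E|^2\leq C_j\lambda^{j/2}|S|^2$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a $k\times n$ standard Gaussian matrix with rows $g_1,\ldots,g_k$.
Wick's formula expresses
$$ \EE|\Gamma^{\otimes j}S|^2
=\sum_{a\in\{1,\ldots,k\}^j}\EE\,S(g_{a_1},\ldots,g_{a_j})^2 $$
as a sum over pairings of the $2j$ slots in two copies of $S$. A pairing with $r$
pairs inside each copy contributes $|\tr^rS|^2$, times the number of $a$ for which
paired slots carry equal labels. The pairs inside the first copy already limit
this number to $k^{j-r}$. Equality holds when the internal pairs are the same in
both copies and each remaining slot is paired with its twin. Thus
$$ n^j\Sigma\leq\EE|\Gamma^{\otimes j}S|^2\leq C_jn^j\Sigma, $$
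and $\EE|\Gamma^{\otimes j}S|^4\leq C_jn^{2j}\Sigma^2$ by \eqref{eq_CW}.

The row space $E$ of $\Gamma$ is uniform in $G_{n,k}$ and independent of the
singular values of $\Gamma$. In terms of the extreme singular values,
$$ s_{\min}^j|S_E|\leq|\Gamma^{\otimes j}S|\leq s_{\max}^j|S_E|. $$
It is classical \cite{DS} that $\EE s_{\max}^{2j}\leq C_jn^j$ and
$\EE s_{\min}\geq\sqrt n-\sqrt k$. This gives the lower bound for all $k$, and the
upper bound for $k\leq n/4$. For $k>n/4$ use $|S_E|^2\leq|S|^2\leq4^j\Sigma$.
\end{proof}

For a symmetric tensor $S$ of order $j\geq1$, the \emph{Appell polynomial} of $S$
with respect to $X$ is
$$ P_S(x)=\Big\langle S,\ \nabla_z^j\,e^{\langle z,x\rangle-\Lambda(z)}
\big|_{z=0}\Big\rangle. $$
It satisfies $\nabla^jP_S\equiv j!\,S$. Since
$\EE\nabla_x^ie^{\langle z,X\rangle-\Lambda(z)}=z^{\otimes i}$, it also satisfies
$\EE\nabla^iP_S(X)=0$ for $0\leq i<j$. Repeated use of \eqref{eq_KLS} therefore
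gives
\begin{equation}\label{eq_appell}
\EE P_S(X)^2+\EE|\nabla P_S(X)|^2\leq C_j|S|^2.
\end{equation}
Such bounds appear in \cite{BK, BKL}, and the first assertion of the next lemma is
in \cite{BKL}. We also need to know that one contraction costs no factor of $n$.

\begin{lemma}\label{lem_cumulants}
For $j\geq2$ and $u\in\RR^n$ we have $|\kappa_j(u,\cdot)|\leq C_j|u|$. For
$j\geq3$,
$$ |\kappa_j|^2+|\tr\kappa_j|^2\leq C_jn
\qquad\text{and}\qquad
\EE_E|(\kappa_j)_E|^2\leq C_j\left(\lambda^j|\kappa_j|^2+\lambda^2\right). $$
\end{lemma}

\begin{proof}
For a polynomial $f$ let $f^*(z)=\EE f(X)e^{\langle z,X\rangle-\Lambda(z)}$. If
$S$ has order $i\geq1$, then $\langle S,\nabla^if^*(0)\rangle=\EE f(X)P_S(X)$.
Since $\EE P_S(X)=0$, the bound \eqref{eq_appell} yields
$$ |\nabla^if^*(0)|^2\leq C_i\Var f(X). $$
For $f(x)=\langle x,u\rangle$ we have $f^*=\partial_u\Lambda$, which proves the
first assertion. Summing over an orthonormal basis gives $|\kappa_j|^2\leq C_jn$.

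For $f(x)=|x|^2$ we have $f^*=\Delta\Lambda+|\nabla\Lambda|^2$, and
$\Var f(X)\leq Cn$ by \eqref{eq_KLS}. Hence
$$ \left|\tr\kappa_j+\nabla^{j-2}|\nabla\Lambda|^2(0)\right|^2\leq C_jn. $$
By the Leibniz rule, $\nabla^{j-2}|\nabla\Lambda|^2(0)$ is a sum of $2^{j-2}$
tensors. Up to a permutation of indices, each has the form
$\sum_i\kappa_a(e_i,\cdot)\otimes\kappa_b(e_i,\cdot)$ with $a+b=j$. Viewed as a
matrix, this tensor has rank at most $n$. Its operator norm is at most $C_j$, by
the first assertion and since $\kappa_1=0$. Its squared norm is thus at most
$C_jn$, and $|\tr\kappa_j|^2\leq C_jn$ follows.

Finally, for $1\leq r\leq j/2$ we get $n^{-r}|\tr^r\kappa_j|^2\leq C_j$, while
$j-r\geq2$. Now apply Lemma \ref{lem_tensor}.
\end{proof}

Let $L=\Delta-\langle x,\nabla\rangle$ be the Ornstein-Uhlenbeck operator. For
every polynomial $Q$ we have the cumulant expansion familiar from Stein's method
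\cite{Barbour},
\begin{equation}\label{eq_barbour}
-\EE LQ(X)=\sum_{j\geq3}\frac{\langle\kappa_j,\EE\nabla^jQ(X)\rangle}{(j-1)!}.
\end{equation}
To verify it, replace $Q$ by $e^{\langle z,x\rangle}$ with $z$ small. Both sides
then equal $(\langle z,\nabla\Lambda(z)\rangle-|z|^2)e^{\Lambda(z)}$, and we
compare Taylor coefficients in $z$.

\begin{lemma}\label{lem_stein}
For $N\geq3$ there is a function $\tau$ on $\RR^n$, with values in the symmetric
tensors of order $N$, such that $\EE|\tau(X)|^2\leq C_Nn$ and
$$ -\EE LF(X)=\sum_{3\leq j<N}\frac{\langle\kappa_j,\EE\nabla^jF(X)\rangle}{(j-1)!}
+\EE\langle\tau(X),\nabla^NF(X)\rangle $$
for every smooth $F$ all of whose derivatives grow at most polynomially.
\end{lemma}

\begin{proof}
Let $\cR(F)$ be the left-hand side minus the sum over $j$. Choosing its homogeneous
parts from the top down, we find a polynomial $Q$ of degree less than $N$ such that
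$G=F-Q$ satisfies $\EE\nabla^jG(X)=0$ for all $j<N$. By \eqref{eq_barbour},
$\cR(Q)=0$. Using \eqref{eq_KLS} repeatedly,
$$ \cR(F)^2=\cR(G)^2=\left(\EE\langle X,\nabla G(X)\rangle\right)^2
\leq n\,\EE|\nabla G(X)|^2\leq C_Nn\,\EE|\nabla^NF(X)|^2. $$
So $\cR(F)$ is a linear functional of $\nabla^NF$, bounded in the $L^2$-space of
the law of $X$. The Riesz representation theorem provides $\tau$.
\end{proof}

For $Y$ with a smooth positive density $p$, put $u=\log(p/\varphi)$ and let
$J(Y)=\EE|\nabla u(Y)|^2$ be the relative Fisher information. Suppose that $Y$ is
the sum of a log-concave vector and an independent non-degenerate Gaussian. Then
$\nabla^2u$ is bounded, and integration by parts gives
\begin{equation}\label{eq_ibp}
-\EE LF(Y)=\EE\langle\nabla F(Y),\nabla u(Y)\rangle
\end{equation}
whenever $\nabla^2F$ is continuous and grows at most polynomially. The next lemma
bounds entropy from both sides in a fixed subspace.

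\begin{lemma}\label{lem_fixed}
Let $\tau$ be as in Lemma \ref{lem_stein}. For every $E\in G_{n,k}$,
\begin{align}
D(X^\sharp_E)&\leq C_N\Big(\sum_{3\leq j<N}|(\kappa_j)_E|^2+\EE|\tau(X)_E|^2\Big),
\label{eq_fixed_upper}\\
D(X_E)&\geq c_j|(\kappa_j)_E|^2\qquad(j\geq3).\label{eq_fixed_lower}
\end{align}
\end{lemma}

\begin{proof}
Let $u$ and $J$ be associated with $X^\sharp_E$. Extend $u$ to $\RR^n$ by composing
with $\Proj_E$, and set $F(x)=\EE u((x+Z)/\sqrt2)$. By \eqref{eq_ibp}, and since $L$
commutes with the Ornstein-Uhlenbeck semigroup,
$$ J=-\EE Lu(X^\sharp)=-\EE LF(X). $$
For $h$ of polynomial growth, Parseval's identity for Hermite polynomials reads
$$ \sum_{i\geq0}\frac{|\nabla_x^i\,\EE h(x+Z)|^2}{i!}=\EE h(x+Z)^2. $$
Apply it to the partial derivatives of $u(\cdot/\sqrt2)$. We see that all
derivatives of $F$ grow at most polynomially, and that
$\EE|\nabla^jF(X)|^2\leq(j-1)!\,J$ for $j\geq1$. Moreover $F(x)$ depends only on
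$\Proj_Ex$, so $\langle S,\nabla^jF\rangle=\langle S_E,\nabla^jF\rangle$ for any
$S$. Lemma \ref{lem_stein} and the Cauchy-Schwarz inequality give
$$ J\leq C_N\sqrt J\,\Big(\sum_{3\leq j<N}|(\kappa_j)_E|
+\sqrt{\EE|\tau(X)_E|^2}\Big). $$
Since $J<\infty$, the Gaussian logarithmic Sobolev inequality
$D(X^\sharp_E)\leq J/2$ implies \eqref{eq_fixed_upper}.

For $t>0$, the vector $Y_t=e^{-t}X_E+\sqrt{1-e^{-2t}}Z_E$ is isotropic and
log-concave in $E$. Its $j$-th cumulant is $S=e^{-jt}(\kappa_j)_E$. Let $P_S$ be the
Appell polynomial with respect to $Y_t$. By \eqref{eq_barbour}, \eqref{eq_ibp} and
\eqref{eq_appell},
$$ j|S|^2=-\EE LP_S(Y_t)\leq C_j|S|\sqrt{J(Y_t)}. $$
Thus $J(Y_t)\geq c_je^{-2jt}|(\kappa_j)_E|^2$. De Bruijn's identity
$D(X_E)=\int_0^\infty J(Y_t)\,dt$ now gives \eqref{eq_fixed_lower}.
\end{proof}

\begin{corollary}\label{cor_reduction}
Theorem \ref{thm_main2} holds provided that there is a universal integer $M\geq1$
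with
\begin{equation}\label{eq_trade}
\cD_k(X)\leq\cD_{Mk}(X^\sharp)+\frac{Ck}{n^2}
\qquad\text{whenever }Mk\leq n/2.
\end{equation}
\end{corollary}

\begin{proof}
The lower bound in \eqref{eq_main2} follows from \eqref{eq_fixed_lower} and Lemma
\ref{lem_tensor}. For the upper bound, average \eqref{eq_fixed_upper} over $E$,
with $N=2q$. The function $\tau$ does not depend on $E$, so Lemma \ref{lem_tensor}
gives $\EE_E\EE|\tau(X)_E|^2\leq C_qn\lambda^q$. Lemma \ref{lem_cumulants} bounds
the other terms, and shows that $\lambda^j|\kappa_j|^2\leq C_qn\lambda^q$ for
$q\leq j<2q$. Hence, for every $k$,
$$ \cD_k(X^\sharp)\leq
C_q\Big(\sum_{3\leq j<q}\lambda^j|\kappa_j|^2+n\lambda^q+\lambda^2\Big). $$
If $Mk\leq n/2$, use this with $Mk$ in place of $k$, together with
\eqref{eq_trade} and $k/n^2\leq\lambda^2$. Otherwise $\lambda>1/(2M)$, and
\eqref{eq_slicing} gives $\cD_k(X)\leq Cn\leq C_qn\lambda^q$.
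\end{proof}

\section{One-dimensional marginals in the non-isotropic case}\label{sec_one}

For a real, log-concave random variable $\xi$, let $D^*(\xi)$ be the relative
entropy of $(\xi-\EE\xi)/\sqrt{\Var\xi}$. Then $0\leq D^*(\xi)\leq C$ by
\eqref{eq_slicing}, and
\begin{equation}\label{eq_split}
D(\xi)=D^*(\xi)+\frac{(\EE\xi)^2}{2}+\frac{\psi(\Var\xi)}{2},
\qquad\text{where }\psi(v)=v-1-\log v.
\end{equation}

\begin{proposition}\label{prop_one}
If $W$ is log-concave in $\RR^m$ with covariance matrix $A$, then
$$ \EE_\theta D^*(\langle W,\theta\rangle)
\leq C\left(\frac{\|A\|_{op}}{\tr A}\right)^2. $$
\end{proposition}

We first compare $D^*$ with a truncated $\chi^2$-divergence, from which the
contribution of the variance has been subtracted.

\begin{lemma}\label{lem_chi}
Let $\xi$ be centered and log-concave, with density $p$ and variance $1+s$. For
$R\geq1$ put $T_R=\int_{|t|>R}t^6(p+\varphi)\,dt$. Then
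$$ D^*(\xi)\leq5\left(\int_{-R}^R\frac{p^2}{\varphi}\,dt-1-\frac{s^2}{2}\right)
+Cs^4+CT_R. $$
\end{lemma}

\begin{proof}
If $|s|>1/2$, this holds because $D^*(\xi)\leq C$. Suppose that $|s|\leq1/2$, so
that $p\leq C$. Define
$$ f=p/\varphi,\qquad h(t)=s(t^2-1)/2,\qquad r=f-1-h,\qquad w=\max\{1+h,1/2\}. $$
Then $\int r\,d\gamma=\int rh\,d\gamma=0$ and $\int w\,d\gamma\geq1$. Therefore
\begin{equation}\label{eq_decomp}
D(\xi)\leq\int(1+h)\log w\,d\gamma
+\int\Big[r(\log w-h)+f\log\frac fw-f+w\Big]d\gamma.
\end{equation}
Treating the cases $|h|\leq1/2$ and $|h|>1/2$ separately, we have pointwise
$$ |w-1-h|+|\log w-h|\leq Ch^2,\qquad
(1+h)\log w\leq h+\frac{h^2}{2}-\frac{h^3}{6}+Ch^4. $$
The first three moments of $h$ under $\gamma$ are $0$, $s^2/2$ and $s^3$. So the
first integral in \eqref{eq_decomp} is at most
$$ \frac{s^2}{4}-\frac{s^3}{6}+Cs^4\leq\frac{\psi(1+s)}{2}+Cs^4. $$
Since $f\log(f/w)-f+w\leq(f-w)^2/w\leq4r^2+Ch^4$, the bracket in \eqref{eq_decomp}
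is at most $5r^2+Ch^4$. For $|t|>R$ it is also at most $C(f+1)t^6$, because
$\log(f/w)\leq Ct^2$ there. In view of \eqref{eq_split},
$$ D^*(\xi)\leq5\int_{-R}^Rr^2\,d\gamma+Cs^4+CT_R. $$
Finally, $f^2-r^2=2f(1+h)-(1+h)^2$. The $\gamma$-integral of this function over
$\RR$ is $1+s^2/2$, and its integral over $\{|t|>R\}$ is at most $CT_R$ in absolute
value.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_one}]
Normalize so that $\EE W=0$, $\tr A=1$ and $A$ is diagonal, with entries $a_i$. Put
$\delta=\max a_i$. Since $D^*\leq C$, we may assume that $\delta\leq1/12$. Let $W'$
be an independent copy of $W$, and set
$$ \alpha=|W|^2-1,\qquad\alpha'=|W'|^2-1,\qquad\rho=\langle W,W'\rangle. $$

\emph{Step 1: moments.} We have $\EE\rho=\EE\alpha\alpha'=0$ and
$\EE\rho^2=\tr A^2\leq\delta$. Also $\EE\alpha^2\leq C\delta$ by \eqref{eq_KLS}.
Thus \eqref{eq_CW} gives
\begin{equation}\label{eq_moments}
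\EE|\alpha|^r+\EE|\rho|^r\leq C_r\delta^{r/2}\qquad(r\geq1).
\end{equation}
Two cubic moments are smaller than this suggests. Apply Lemma \ref{lem_cumulants}
to $T=\kappa_3(A^{-1/2}W)$ for the first, and the Cauchy-Schwarz inequality for the
second:
\begin{equation}\label{eq_cubic}
\begin{aligned}
\EE\rho^3&=\sum_{i,j,l}a_ia_ja_lT_{ijl}^2
\leq\delta^2\sum_ia_i|T(e_i,\cdot)|^2\leq C\delta^2,\\
\EE\rho\alpha\alpha'&=|\EE\alpha W|^2\leq\delta\,\EE\alpha^2\leq C\delta^2.
\end{aligned}
\end{equation}
We also claim that
\begin{equation}\label{eq_negative}
\EE|W-W'|^{-2}\leq C.
\end{equation}
Following \cite{K26}, we project to three dimensions. Since $\delta\leq1/12$, the
indices can be split into sets $I_1,I_2,I_3$ with $\sum_{i\in I_l}a_i\geq1/4$ for
each $l$. Given signs $\eps_i=\pm1$, let $V_l=\sum_{i\in I_l}\eps_i(W_i-W_i')$. The
vector $V\in\RR^3$ is log-concave with covariance at least $\Id/2$. Its density is
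therefore at most $C$, and $\EE|V|^{-2}\leq C$. The average of $|V|^2$ over all signs
is $|W-W'|^2$, so Jensen's inequality gives \eqref{eq_negative}.

\medskip
\emph{Step 2: the error terms.} As $D^*$ is scale-invariant, we may replace $\theta$
by a standard Gaussian vector $g$, independent of $W,W'$. For each $g\neq0$ apply
Lemma \ref{lem_chi} to $\xi=\langle W,g\rangle$, whose density we call $p_g$, with
$$ R^2=32\log(1/\delta),\qquad s=\langle Ag,g\rangle-1. $$
Here $\EE s^2=2\tr A^2$, and $\EE s^4\leq C\delta^2$ by \eqref{eq_CW}. Under the
joint law of $(W,g)$, the variable $\xi$ is distributed as $|W|g_1$. By
\eqref{eq_moments}, $\EE\xi^{12}\leq C$ and
$$ \PP(|\xi|>R)\leq\PP(|W|>2)+2e^{-R^2/8}\leq C\delta^4. $$
Hence $\EE T_R\leq C\delta^2$ by the Cauchy-Schwarz inequality. What is left to
prove is
\begin{equation}\label{eq_second}
\EE\int_{-R}^R\frac{p_g^2}{\varphi}\,dt\leq1+\tr A^2+C\delta^2.
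\end{equation}

\emph{Step 3: the two-point kernel.} Let $\xi'=\langle W',g\rangle$. Given
$(W,W')$, the pair $(\xi,\xi')$ is Gaussian. Its covariance has determinant
$\omega=(1+\alpha)(1+\alpha')-\rho^2$, which is almost surely positive. Its density
on the diagonal is
$$ \phi(t,t)=\frac{1}{2\pi\sqrt\omega}
\exp\Big(-\frac{t^2|W-W'|^2}{2\omega}\Big). $$
Put $\mathcal K=\int_{-R}^R\phi(t,t)/\varphi(t)\,dt$, and consider
$$ U_\eps=\frac{1_{\{|\xi-\xi'|<\eps,\ |\xi|\leq R\}}}{2\eps\,\varphi(\xi)}. $$
Conditioning on $g$ and using Fatou's lemma, the left-hand side of
\eqref{eq_second} is at most $\liminf_{\eps\to0}\EE U_\eps$. On the other hand,
$\EE[U_\eps\mid W,W']$ tends to $\mathcal K$ and is bounded by
$e^{R^2/2}/|W-W'|$, which is integrable by \eqref{eq_negative}. So the left-hand
side of \eqref{eq_second} is at most $\EE\mathcal K$, and
$\mathcal K\leq\delta^{-16}/|W-W'|$.

Let $\Omega$ be the event that $|\rho|,|\alpha|,|\alpha'|\leq1/4$. On $\Omega$ we
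extend the integral defining $\mathcal K$ to the whole line, and obtain
$$ \mathcal K\leq\left(|W-W'|^2-\omega\right)^{-1/2}
=\left((1-\rho)^2-\alpha\alpha'\right)^{-1/2}. $$
Expanding to third order, we conclude that almost surely
$$ \mathcal K\leq\Big[1+\rho+\rho^2+\rho^3+\frac{\alpha\alpha'}{2}(1+3\rho)
+C(\rho^4+\alpha^4+\alpha'^4)\Big]+\frac{\delta^{-16}\,1_{\Omega^c}}{|W-W'|}. $$
Here $C$ is taken large enough that the bracket is non-negative off $\Omega$. By
Step 1, the bracket has expectation at most $1+\tr A^2+C\delta^2$. By
\eqref{eq_moments}, $\PP(\Omega^c)\leq C\delta^{36}$. The last term thus has
expectation at most $C\delta^2$, by \eqref{eq_negative} and the Cauchy-Schwarz
inequality. This proves \eqref{eq_second}.
\end{proof}

\section{Entropy increments and removal of the noise}\label{sec_remove}

Adding noise to a one-dimensional marginal may destroy most of the term $D^*$ in
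\eqref{eq_split}, but Proposition \ref{prop_one} controls that term. The other two
terms change only by a bounded factor, unless the variance is very small. The next
lemma makes this precise.

\begin{lemma}\label{lem_compare}
Let $W$ be log-concave in $\RR^m$, not necessarily centered, with covariance $A$.
Put $\ell=-\frac1m\log\det A$, and let $\zeta$ be an independent standard Gaussian
variable. For every $K\geq1$,
$$ \EE_\theta D(\langle W,\theta\rangle)\leq
CK\,\EE_\theta D\Big(\frac{\langle W,\theta\rangle+\zeta}{\sqrt2}\Big)
+\frac{C}{m^2}+(\ell-K)_+. $$
\end{lemma}

\begin{proof}
Take $A$ diagonal, with entries $a_i$. Put $v=\langle A\theta,\theta\rangle$ and
\begin{equation}\label{eq_beta}
\beta^2=\EE_\theta(v-1)^2=\frac{(\tr(A-\Id))^2+2|A-\Id|^2}{m(m+2)},
\qquad\beta\geq0.
\end{equation}
Applying \eqref{eq_CW} to the Gaussian quadratic form $\langle(A-\Id)g,g\rangle$ and
passing to polar coordinates, we get $\EE_\theta(v-1)^4\leq C\beta^4$. By the
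Paley-Zygmund inequality, $|v-1|\geq\beta/2$ with probability at least $c$. Since
$\psi((1+v)/2)\geq c\min\{|v-1|,|v-1|^2\}$, formula \eqref{eq_split} gives
$$ \EE_\theta D\Big(\frac{\langle W,\theta\rangle+\zeta}{\sqrt2}\Big)
\geq\frac{|\EE W|^2}{4m}+c\min\{\beta,\beta^2\}. $$
The mean contributes $|\EE W|^2/(2m)$ to $\EE_\theta D(\langle W,\theta\rangle)$.
By \eqref{eq_split} again, it is therefore enough to prove
\begin{equation}\label{eq_goal}
\EE_\theta\left[D^*(\langle W,\theta\rangle)+\psi(v)\right]
\leq CK\min\{\beta,\beta^2\}+\frac{C}{m^2}+(\ell-K)_+.
\end{equation}

Suppose first that $\beta\leq1/2$. Then $\tr A=m\,\EE_\theta v\geq m/2$, while
$\|A\|_{op}\leq1+2m\beta$ by \eqref{eq_beta}. Proposition \ref{prop_one} yields
$$ \EE_\theta D^*(\langle W,\theta\rangle)\leq C(m^{-2}+\beta^2). $$
Jensen's inequality with the weights $a_i/\tr A$ gives
$$ \EE_\theta v^{-1/4}\leq(\tr A)^{-1/4}\,\EE_\theta|\theta_1|^{-1/2}\leq C. $$
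As $\psi(v)\leq C(v-1)^2(1+v^{-1/8})$, the Cauchy-Schwarz inequality shows that
$\EE_\theta\psi(v)\leq C\beta^2$. So \eqref{eq_goal} holds in this case.

Suppose now that $\beta>1/2$, so that $\min\{\beta,\beta^2\}\geq\beta/2\geq1/4$. By
concavity, $\log v\geq\sum_i\theta_i^2\log a_i$. Hence
$$ \EE_\theta\psi(v)\leq\beta+\ell\leq\beta+K+(\ell-K)_+. $$
Together with $D^*\leq C$, this gives \eqref{eq_goal}.
\end{proof}

For conditional laws, the slicing theorem makes the last term in Lemma
\ref{lem_compare} negligible.

\begin{lemma}\label{lem_det}
Let $(Y,W)$ be isotropic and log-concave in $\RR^d\times\RR^m$, with
$0\leq d\leq m$. Put $\ell(y)=-\frac1m\log\det\Cov(W\mid Y=y)$. For a universal
constant $K\geq1$,
$$ \EE(\ell(Y)-K)_+\leq4e^{-m}. $$
\end{lemma}

\begin{proof}
If $d=0$ then $\ell=0$. Otherwise, let $p$ be the density of $Y$. Gaussians maximize
entropy for a given covariance, so a density on $\RR^m$ with covariance $A$ has
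supremum at least $(2\pi e)^{-m/2}(\det A)^{-1/2}$. By \eqref{eq_slicing}, the
conditional density of $W$ given $Y=y$ is at most $C^m/p(y)$. Consequently
$e^{m\ell(y)/2}\leq C^m/p(y)$.

Log-concavity gives $\sqrt{p(y)p(y_0)}\leq p((y+y_0)/2)$ for all $y,y_0$.
Integrating in $y$, and using $\sup p\geq(2\pi e)^{-d/2}$, we get
$\int\sqrt p\leq2^d/\sqrt{\sup p}\leq C^d$. Thus
$$ \EE e^{m\ell(Y)/4}\leq C^m\int\sqrt p\leq e^{Bm} $$
for a universal $B>0$. Take $K=4(B+1)$ and use $x_+\leq4e^{mx/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main2}]
By Corollary \ref{cor_reduction}, we need only establish \eqref{eq_trade}. Let
$\theta_1,\ldots,\theta_n$ be a uniformly random orthonormal basis, independent of
$(X,Z)$, and put
$$ \xi_i=\langle X,\theta_i\rangle,\qquad\eta_i=\langle X^\sharp,\theta_i\rangle. $$
All entropies below are computed with the basis fixed. For $a+b\leq n$, let $H(a,b)$
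be the average over the basis of $D(Y_{a,b})$, where
$$ Y_{a,b}=(\xi_1,\ldots,\xi_a,\eta_{a+1},\ldots,\eta_{a+b}) $$
and $H(0,0)=0$. These numbers are finite by \eqref{eq_slicing}. We have
$H(k,0)=\cD_k(X)$ and $H(0,k)=\cD_k(X^\sharp)$.

Write $D(\xi\mid Y)$ for the mean, over $Y$, of the relative entropy of the
conditional law of $\xi$. The chain rule says that $D(Y,\xi)=D(Y)+D(\xi\mid Y)$. The
basis vectors are exchangeable, so for $a+b<n$,
\begin{align*}
H(a+1,b)-H(a,b)&=\EE D(\xi_n\mid Y_{a,b}),\\
H(a,b+1)-H(a,b)&=\EE D(\eta_n\mid Y_{a,b}).
\end{align*}
Relative entropy is convex, so conditioning on more variables can only increase
$D(\eta_n\mid\cdot)$. Hence $H(a,b)$ is convex in $b$.

Suppose that $d=a+b\leq n/2$, and fix $\theta_1,\ldots,\theta_d$. Let $W$ be the
projection of $X$ onto their orthogonal complement, which has dimension
$m=n-d\geq n/2$. The vector $\theta_n$ is uniform on the unit sphere of this
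complement. The pair $(Y_{a,b},W)$ is isotropic, and it is log-concave as a linear
image of $(X,Z)$. For each value of $\theta_n$,
$$ \xi_n=\langle W,\theta_n\rangle,\qquad
\eta_n=\frac{\langle W,\theta_n\rangle+\langle Z,\theta_n\rangle}{\sqrt2}, $$
where $\langle Z,\theta_n\rangle$ is independent of $(Y_{a,b},W)$. Apply Lemma
\ref{lem_compare} to the conditional law of $W$ given $Y_{a,b}=y$, with $K$ from
Lemma \ref{lem_det}. Then average over $y$ and over $\theta_1,\ldots,\theta_d$. For
a universal integer $M\geq1$ this gives
$$ H(a+1,b)-H(a,b)\leq M\left[H(a,b+1)-H(a,b)\right]+\frac{C}{n^2}. $$
If also $a+b+M\leq n$, convexity in $b$ bounds the first term on the right by
$H(a,b+M)-H(a,b)$. Therefore
$$ H(a+1,b)\leq H(a,b+M)+\frac{C}{n^2}. $$
When $Mk\leq n/2$, this applies to $(a,b)=(k-1-i,Mi)$ for $i=0,\ldots,k-1$, since
then $a+b+M\leq Mk$. Adding the $k$ inequalities gives
$H(k,0)\leq H(0,Mk)+Ck/n^2$, which is \eqref{eq_trade}.
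\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Theorem \ref{thm_main2} with $q=3$ gives
$\cD_k(X)\leq C(k^3+k^2)/n^2\leq2Ck^3/n^2$. If the third moments vanish, then
$\kappa_3=0$ and we take $q=4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_sharp}]
Let $j=3$ in the exponential case, where $\kappa_3=2\sum_ie_i^{\otimes3}$. Let $j=4$
for the cube, where $\kappa_3=0$ and $\kappa_4=-\frac65\sum_ie_i^{\otimes4}$. For
$S=\kappa_j$, the quantity $\Sigma$ of Lemma \ref{lem_tensor} equals
$$ 4(n\lambda^3+\lambda^2)\qquad\text{and}\qquad
\tfrac{36}{25}(n\lambda^4+\lambda^3+\lambda^2), $$
respectively. Thus $s=|(\kappa_j)_E|$ satisfies
\begin{equation}\label{eq_s}
\EE_Es^2\geq c\eps^2,\qquad\EE_Es^4\leq C\eps^4.
\end{equation}
The first assertion now follows from \eqref{eq_fixed_lower}.

Fix $E$ with $s>0$, and let $Q$ be the Appell polynomial of $(\kappa_j)_E/s$ with
respect to $Z_E$. The cumulants of $X_E$ and $Z_E$ agree below order $j$, so the
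Appell polynomial of the same tensor with respect to $X_E$ is $Q-s$. Hence
$\EE Q(Z_E)=0$ and $\EE Q(X_E)=s$, and both variances are at most $C$ by
\eqref{eq_appell}. Let $p$ be the density of $X_E$. Using the Cauchy-Schwarz
inequality twice,
$$ s^2\leq\int|p-\varphi|\int Q^2|p-\varphi|
\leq2d_E\,\|\sqrt p-\sqrt\varphi\|_2\Big(2\int Q^4(p+\varphi)\Big)^{1/2}. $$
The last factor is at most $C(1+s^2)$ by \eqref{eq_CW}. The Hellinger distance
satisfies $\|\sqrt p-\sqrt\varphi\|_2^2\leq\min\{2,D(X_E)\}$. Divide by $1+s^2$ and
average over $E$. By \eqref{eq_s}, the Cauchy-Schwarz inequality and Theorem
\ref{thm_main},
$$ c\min\{1,\eps^2\}\leq\frac{(\EE_Es^2)^2}{\EE_E(s^2+s^4)}
\leq\EE_E\frac{s^2}{1+s^2}\leq C\sqrt{\EE_Ed_E^2}\,\min\{1,\eps\}. $$
This is the second assertion.

For the third we may assume that $\eps$ exceeds a large universal constant.
Chebyshev's inequality, applied to the set $\{Q>s/2\}$ under both measures, gives
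$d_E\geq1-C/s^2$. Realize $E$ as the span of the first $k$ rows of a uniform
$U\in SO(n)$. Changing one tensor factor at a time and using
$|\kappa_j(u,\cdot)|\leq2|u|$, we see that $s$ is a $2j$-Lipschitz function of $U$ in
the Hilbert-Schmidt metric. The Poincar\'e inequality on $SO(n)$ gives
$\Var s\leq C$. Together with \eqref{eq_s}, this shows that $s\geq c\eps$ outside a
set of measure at most $C/\eps^2$. Hence $\EE_Ed_E\geq1-C/\eps^2$.
\end{proof}

\end{document}
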